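\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\cR}{\mathcal R}
\renewcommand{\div}{\mathop{\mathrm{div}}}

\begin{document}

\title[Global Weak Solutions below the Exponent $3/2$]
{Global Weak Solutions of the Compressible Navier-Stokes and
Navier-Stokes-Poisson Systems below the Adiabatic Exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a viscous gas with pressure $a\rho^\gamma$ in a bounded three
dimensional domain. The existence theory of Lions and Feireisl requires
$\gamma>3/2$. We prove that global weak solutions exist for all data of finite
energy if $\gamma>27/22$, which includes the value $7/5$ for air. For a
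self-gravitating gas, whose energy is indefinite, we obtain such solutions for
all finite energy data if $\gamma>4/3$, and for data below the Chandrasekhar
mass if $\gamma=4/3$. The main step is a new space-time estimate for the density.
\end{abstract}

\maketitle

\section{Introduction}

The motion of a viscous gas is governed by the balance of mass and momentum
together with a law for the pressure. For an isentropic gas the pressure is a
power of the density. The exponent $\gamma$ equals $5/3$ for a monatomic gas
and $7/5$ for a diatomic gas like air. It is about $4/3$ for many polyatomic
gases, and $4/3$ is also the exponent of relativistic stellar matter. Of these
values only the first is covered by the classical theory of global weak
solutions in three dimensions.

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary. The density
$\rho=\rho(t,x)\ge0$ and the velocity $u=u(t,x)$, both extended by zero outside
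$\Omega$, are to satisfy
\begin{gather}
\pa_t\rho+\div(\rho u)=0, \label{mass}\\
\pa_t(\rho u)+\div(\rho u\otimes u)+a\nabla\rho^\gamma
=\div S(u)+G\rho\nabla U, \label{mom}\\
U=|x|^{-1}*\rho \label{pot}
\end{gather}
in $\Omega$, with $u=0$ on $\pa\Omega$. Here $a>0$, and
\[
S(u):=\mu(\nabla u+\nabla u^T)+\lambda(\div u)I,
\qquad \mu>0,\quad 2\mu+3\lambda\ge0,
\]
is the viscous stress. For $G=0$ this is the compressible Navier-Stokes system,
and for $G>0$ it is the gravitational Navier-Stokes-Poisson system. Along
regular solutions the mass $M=\int\rho\,dx$ is constant, and the energy
\[
E:=\frac12\int\rho|u|^2dx+\frac a{\gamma-1}\int\rho^\gamma dx
-\frac G2\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy=:E_K+E_I-E_G
\]
decreases at the rate $\int S(u):\nabla u\,dx\ge\mu\|\nabla u\|_2^2$.

Whether general data of finite energy launch global weak solutions when
$\gamma<3/2$ is a well-known open problem. We answer it in the affirmative for
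$\gamma>27/22\approx1.227$ if $G=0$, and for $\gamma\ge4/3$ if $G>0$, with a
size restriction on the mass at $\gamma=4/3$; see Theorem~\ref{main}. No
symmetry is assumed and vacuum is allowed. The range $1<\gamma\le27/22$ is not
settled here.

There are two difficulties. If $G>0$ the energy is indefinite, and for
$\gamma=4/3$ the term $E_G$ is of the same order as $E_I$. Kunzinger, Rein,
Steinbauer, and Teschl \cite{KRST} met this situation for the relativistic
Vlasov-Klein-Gordon system. They observed that the constant in the critical
estimate depends only on conserved norms. A restriction on these norms therefore
makes the energy coercive, uniformly along a regularization which respects the
energy balance. We follow their scheme.

The second difficulty is present also for $G=0$: the resulting bounds do not
suffice to pass to the limit. Since $u(t)\in L^6$, concentration of the flux
$\rho u\otimes u$ is excluded if $\rho$ is bounded in some $L^q$ with $q>3/2$.
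The energy gives $q=\gamma$, and the usual pressure estimate gives
$q=5\gamma/3-1$, which is no gain for $\gamma\le3/2$. For the Euler equations,
Serre \cite{Se} obtained $q=\gamma+1/3$ by testing the conservation laws with
the space-time gradient of a convex solution of a Monge-Amp\`ere equation. The
Hessian of such a function is merely a measure and cannot be paired with the
viscous stress, which lies in $L^2$. We modify his test function in two ways.
We cap its spatial Hessian by passing to a Lasry-Lions envelope \cite{LL}, which
preserves convexity and a usable lower bound. We also localize it to a family of
ellipsoids of small total volume. The spatial Hessian is then bounded in $L^2$,
and we obtain every $q<\gamma+1/4$, and somewhat more by iteration.

This estimate is the subject of Section~2. Section~3 provides global solutions
of a regularized system and their energy inequality. In Section~4 we derive the
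uniform bounds and remove the regularization.

We end with some comments on earlier work. Global weak solutions were
constructed by Lions \cite{Li} for $\gamma\ge9/5$ and by Feireisl, Novotn\'y,
and Petzeltov\'a \cite{FNP} for $\gamma>3/2$; for self-gravitating gases in the
latter range see \cite{DFPS}. Hu estimated the size of the possible
concentration set for smaller exponents \cite{Hu1} and treated the borderline
case $\gamma=3/2$ \cite{Hu2}. All $\gamma>1$ can be reached in spherical
symmetry \cite{JZ} and for the stationary problem \cite{PW2}, and in two
dimensions even $\gamma=1$ is admissible \cite{PW1}. We know of no existence
result for general data in three dimensions with $\gamma<3/2$. Once the density
is controlled, our proof of its strong convergence is that of Lions \cite{Li}
and Feireisl \cite{F1}. We include it because our bounds are weaker than the
ones assumed there.

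\section{An estimate for the conservation laws}

We write $z=(t,x)\in\R^4$. The symbols $\nabla$, $\div$, $\Delta$, and $*$ refer
to $x$, while $D^2$ is the Hessian with respect to $z$. For a convex function
$D^2$ is understood in the sense of Alexandrov, i.e., through the second order
Taylor expansion, which exists almost everywhere. By $B_r$ we denote the
Euclidean ball in $\R^4$ of radius $r$ about the origin, by $|\Sigma|$ the
Lebesgue measure of a set, and by $C_w$ a space of weakly continuous functions.

We first construct the test functions.

\begin{lemma}\label{convex}
Let $\Sigma\subset\R^4$ be bounded and measurable with $|\Sigma|>0$, and let
$H>0$. There is a convex function $\phi:\R^4\to\R$ with Lipschitz constant at
most $1$ and $\phi(0)=0$ such that $x\mapsto\frac H2|x|^2-\phi(t,x)$ is convex
for every $t$, and at almost every point of $\Sigma$,
\begin{equation}\label{alt}
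\Delta\phi\ge H\qquad\text{or}\qquad\det D^2\phi\ge|B_1|/|\Sigma|.
\end{equation}
\end{lemma}

\begin{proof}
By Brenier's theorem \cite{Br} there is a convex, $1$-Lipschitz function
$\phi_0$ on $\R^4$ whose gradient carries the normalized Lebesgue measure on
$\Sigma$ to that on $B_1$. By McCann's change of variables formula \cite{Mc},
$\det D^2\phi_0=|B_1|/|\Sigma|$ a.e.\ on $\Sigma$. Put
\[
\phi_1(t,x):=\sup_{h\in\R^3}\Bigl[\phi_0(t,x+h)-\frac H2|h|^2\Bigr],\qquad
\phi(t,x):=\inf_{h\in\R^3}\Bigl[\phi_1(t,x+h)+\frac H2|h|^2\Bigr].
\]
Both functions are finite and $1$-Lipschitz. The first is convex on $\R^4$ as a
supremum of convex functions. The second is convex because the bracket is
jointly convex in $(t,x,h)$. For fixed $t$ let $g(x):=\frac H2|x|^2-\phi_0(t,x)$.
Expanding the squares we find
\[
\frac H2|x|^2-\phi(t,x)=\sup_y\,\inf_w\,\bigl[g(w)+Hy\cdot(x-w)\bigr]=g^{**}(x),
\]
the convex envelope of $g$. So this function is convex, and $\phi\ge\phi_0$.

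Let $z=(t,x)\in\Sigma$ be a point where $D^2\phi$ and $D^2\phi_0$ exist and the
formula for $\det D^2\phi_0$ holds. If $\phi(z)=\phi_0(z)$, then $\phi-\phi_0$
has a minimum at $z$. Hence $D^2\phi(z)\ge D^2\phi_0(z)\ge0$, and the second
alternative holds.

Otherwise $g^{**}(x)<g(x)$. Since $g$ is continuous and superlinear, $x$ is a
finite convex combination $\sum\lambda_ix_i$ with $\lambda_i>0$ and
$g^{**}(x)=\sum\lambda_ig(x_i)$. Not all $x_i$ equal $x$, and $g^{**}$ is affine
on their convex hull. Thus $g^{**}$ is affine on an open segment through $x$.
The second derivative of $\phi$ in the direction of this segment equals $H$, and
by convexity $\Delta\phi(z)\ge H$. Finally we subtract $\phi(0)$.
\end{proof}

In the following theorem no relation between $\rho$, $u$, the pressure $p$, and
the stress $S$ is assumed.

\begin{theorem}\label{key}
Let $1\le q\le5/3$ and $\theta=\theta(q):=q/(3q+1)$. Suppose that $\rho,p\ge0$ and
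\begin{equation}\label{laws}
\pa_t\rho+\div(\rho u)=f_0,\qquad
\pa_t(\rho u)+\div(\rho u\otimes u)+\nabla p=\div S+f
\end{equation}
in $\mathcal D'(\R^4)$, where $f\in L^1(\R^4)$ and, with norms taken over $\R^4$,
\[
\|\rho\|_1+\|\rho\|_q+\|\rho|u|^2\|_1+\|p\|_1+\|S\|_2+\|f_0\|_1\le N .
\]
If $\rho\ge k>0$ and $p\ge P>0$ on a measurable set $\Sigma$, then
\[
P|\Sigma|\le C\bigl(N^{1+\theta}k^{-\theta}+\|f\|_1^{4/3}k^{-1/3}\bigr)
\]
with an absolute constant $C$.
\end{theorem}

\begin{proof}
Dividing $\rho,p,S,f_0,f,k,P$ by $N$ we may assume that $N=1$. Since
$P|\Sigma|\le1$, we may also assume that $k>1$ and $|\Sigma|>0$. Let
$\sigma:=1-1/q\in[0,2/5]$, so that $\theta=1/(4-\sigma)$, and set
\[
\omega:=k^{-\theta},\qquad H:=1/\omega,\qquad c:=\omega^{-\sigma/2},\qquad
\alpha:=|\Sigma|/\omega .
\]
Then
\begin{equation}\label{param}
c\ge1,\qquad c^2k\omega^4=1,\qquad c^2\omega^\sigma=1,\qquad c^5\omega\le1,
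\end{equation}
and $\alpha<1$ because $|\Sigma|\le1/k<\omega$.

\emph{The covering.} Let $B(z,r)$ denote the balls of the norm
$(c^2t^2+|x|^2)^{1/2}$. They have volume $|B_1|r^4/c$. For a.e.\ $z\in\Sigma$ the
ratio $|\Sigma\cap B(z,r)|/|B(z,r)|$ tends to $1$ as $r\to0$ and to $0$ as
$r\to\infty$. Let $r(z)$ be the largest radius at which it equals $\alpha$. Then
$|B(z,r(z))|\le|\Sigma|/\alpha=\omega$, so that
\begin{equation}\label{radius}
r(z)\le(c\omega)^{1/4}.
\end{equation}
By Vitali's lemma there are points $z_j$, with $r_j:=r(z_j)$, such that the balls
$B(z_j,2r_j)$ are disjoint and the balls $B(z_j,10r_j)$ cover almost all of
$\Sigma$. Let $\Sigma_j:=\Sigma\cap B(z_j,r_j)$. The maximality of $r_j$ gives
\[
|\Sigma\cap B(z_j,10r_j)|\le\alpha|B(z_j,10r_j)|=10^4|\Sigma_j|.
\]
Hence we can keep finitely many $j$ in such a way that, with
$V:=\bigcup_jB(z_j,2r_j)$,
\begin{equation}\label{cover}
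\sum_j|\Sigma_j|\ge10^{-5}|\Sigma|,\qquad
|V|=\frac{16}\alpha\sum_j|\Sigma_j|\le16\,\omega .
\end{equation}

\emph{The test function.} The map $\Lambda_jz:=(c(t-t_j),x-x_j)/r_j$ takes
$\Sigma_j$ to a subset of $B_1$ of measure $\alpha|B_1|$. Let $\phi_j$ be the
function which Lemma~\ref{convex} assigns to this subset and to $H$, and let
$\phi_j^\eps$, $0<\eps<1$, be a standard mollification of it on $\R^4$. This
function is convex and $1$-Lipschitz, $|\phi_j^\eps|\le3$ on $B_2$, and
$0\le\nabla^2\phi_j^\eps\le HI$. By the divergence theorem,
\begin{equation}\label{hess}
\int_{B_2}|\nabla^2\phi_j^\eps|^2dz\le H\int_{B_2}\Delta\phi_j^\eps\,dz\le CH .
\end{equation}
Fix $\psi\in C_c^\infty(B_2)$ with $\psi\ge0$ and $\psi=1$ on $B_1$, and put
\[
\Psi:=\sum_jr_j^2\,(\psi\phi_j^\eps)\circ\Lambda_j .
\]
The summands have disjoint supports. We test the two equations in \eqref{laws}
with $\pa_t\Psi$ and $\nabla\Psi$ respectively and add them. This yields
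\begin{equation}\label{virial}
\sum_j\int A:\bigl(D^2(\psi\phi_j^\eps)\bigr)\circ\Lambda_j\,dz
=\int\bigl(S:\nabla^2\Psi-f_0\,\pa_t\Psi-f\cdot\nabla\Psi\bigr)\,dz,
\end{equation}
where
\[
A:=\rho\,(c,u)\otimes(c,u)+\mathrm{diag}(0,p,p,p)\ge0,\qquad
\det A=c^2\rho p^3 .
\]

\emph{Upper bounds.} By \eqref{param}--\eqref{hess},
\[
\|\nabla^2\Psi\|_2^2\le C(1+H)\omega\le C,\qquad
|\pa_t\Psi|\le Cc(c\omega)^{1/4}\le C,\qquad
|\nabla\Psi|\le C(c\omega)^{1/4}.
\]
Moreover $D^2(\psi\phi_j^\eps)\ge\psi D^2\phi_j^\eps-CI$ on $B_2$, and by
H\"older's inequality
\[
\int_V\mathrm{tr}\,A\,dz\le c^2|V|^\sigma\|\rho\|_q+\|\rho|u|^2\|_1+3\|p\|_1\le C .
\]
We insert these bounds into \eqref{virial}. The remaining integrands
$A:(\psi D^2\phi_j^\eps)\circ\Lambda_j$ are nonnegative, and
$D^2\phi_j^\eps\to D^2\phi_j$ a.e.\ as $\eps\to0$. By Fatou's lemma,
\begin{equation}\label{upper}
\sum_j\int_{\Sigma_j}A:(D^2\phi_j)\circ\Lambda_j\,dz
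\le C\bigl(1+(c\omega)^{1/4}\|f\|_1\bigr).
\end{equation}

\emph{The lower bound.} Where the first alternative in \eqref{alt} holds, the
integrand in \eqref{upper} is at least $PH$. Where the second one holds, it is at
least $(c^2kP^3/\alpha)^{1/4}$, since $A:A'\ge4(\det A\det A')^{1/4}$ for positive
semidefinite $4\times4$ matrices. Put $X:=P|\Sigma|/\omega$. Then
\[
|\Sigma|PH=X,\qquad
|\Sigma|\,(c^2kP^3/\alpha)^{1/4}=(c^2k\omega^4)^{1/4}X^{3/4}=X^{3/4}.
\]
So \eqref{cover} and \eqref{upper} imply that
$\min\{X,X^{3/4}\}\le C(1+(c\omega)^{1/4}\|f\|_1)$, and therefore
\[
P|\Sigma|=\omega X\le C\bigl(\omega+(c\omega^4)^{1/3}\|f\|_1^{4/3}\bigr).
\]
As $c\omega^4=1/(ck)\le1/k$, this is the assertion.
\end{proof}

\section{Global weak solutions of the regularized system}

From now on $1<\gamma\le3/2$. We write $m=\rho u$ and
$E_K=\frac12\int|m|^2/\rho\,dx$. Where $\rho=0$, the integrand is $0$ if $m=0$ and
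$\infty$ otherwise. This functional of $(\rho,m)$ is convex and weakly lower
semicontinuous. For $0<\delta<1$ let
\[
p_\delta(\rho):=a\rho^\gamma+\delta\rho^6,\qquad
E_\delta:=E_K+E_I+\frac\delta5\int\rho^6dx .
\]
The pressure $p_\delta$ is increasing and grows like $\rho^6$, so the theory of
Lions and Feireisl applies to it; see \cite[Ch.~7]{Li} and \cite[Ch.~7]{F2}.

\begin{theorem}[Lions, Feireisl]\label{LF}
Let $T>0$ and $g\in L^\infty(]0,T[\times\Omega)$, and let initial data for
$(\rho,m)$ with $\rho\ge0$ and finite $E_\delta$ be given. There exist
$0\le\rho\in C_w([0,T];L^6)$ and $u\in L^2(0,T;H_0^1(\Omega))$ with
$m=\rho u\in C_w([0,T];L^{12/7})$ which attain these data, solve \eqref{mass} in
$\mathcal D'(]0,T[\times\R^3)$, solve
\begin{equation}\label{regmom}
\pa_tm+\div(m\otimes u)+\nabla p_\delta(\rho)=\div S(u)+\rho g
\end{equation}
in $\mathcal D'(]0,T[\times\Omega)$, and satisfy
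\begin{equation}\label{LFenergy}
E_\delta(t)+\int_0^t\!\!\int S(u):\nabla u\,dx\,ds
\le E_\delta(0)+\int_0^t\!\!\int m\cdot g\,dx\,ds
\end{equation}
for almost every $t$.
\end{theorem}

By lower semicontinuity \eqref{LFenergy} then holds for every $t\in[0,T]$.

We also recall two facts from the theory of DiPerna and Lions \cite{DL}; see
also \cite[Ch.~6]{NS}. Let $\mathcal B$ be the set of all $b\in C^1([0,\infty[)$
with $b(0)=0$ and compactly supported $b'$. Suppose that
$u\in L^2(0,T;H_0^1(\Omega))$, $0\le w\in L^2$, $h\in L^1$, and
$\pa_tw+\div(wu)=h$ on $]0,T[\times\R^3$. Then
\begin{equation}\label{renorm}
\pa_tb(w)+\div(b(w)u)+\bigl(b'(w)w-b(w)\bigr)\div u=b'(w)h,
\qquad b\in\mathcal B .
\end{equation}
A solution of \eqref{mass}, square integrable or not, is called renormalized if
it satisfies \eqref{renorm} with $h=0$. The second fact is that a renormalized
solution in $C_w([0,T];L^\gamma(\Omega))$ belongs to $C([0,T];L^1(\Omega))$.

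Now let $0\le\rho_0\in L^\gamma(\Omega)$ and $m_0$ with $E_K<\infty$ be given, and
let $M:=\int\rho_0\,dx$. We use the regularized data and kernel
\[
\rho_{0,\delta}:=\min\{\rho_0,\delta^{-1/12}\},\qquad
m_{0,\delta}:=\frac{\rho_{0,\delta}}{\rho_0}\,m_0,\qquad
K_\delta(x):=(|x|^2+\delta^2)^{-1/2},
\]
with $m_{0,\delta}=0$ where $\rho_0=0$. Note that $K_\delta\le|x|^{-1}$,
$|\nabla K_\delta|\le|x|^{-2}$, and $|\nabla^2K_\delta|\le C\delta^{-3}$. Let
$t_j:=j\delta^4$. We apply Theorem~\ref{LF} successively on the intervals
$[t_j,t_{j+1}]$ with the bounded force
\[
g(t):=G\,\nabla K_\delta*\rho(t_j),\qquad t_j\le t<t_{j+1}.
\]
By weak continuity the pieces form a solution of \eqref{mass}, \eqref{regmom},
\eqref{LFenergy} on $[0,\infty[$. We call it the regularized solution. It is
renormalized because $\rho$ is square integrable. Its energy balance is almost
that of the original system.

\begin{lemma}\label{balance}
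Let $E_{G,\delta}:=\frac G2\int\rho\,K_\delta*\rho\,dx$ and
$e(t):=\sup_{s\le t}E_K(s)$. For all $t\ge0$ the regularized solution satisfies
\begin{gather}
\|g(t)-G\,\nabla K_\delta*\rho(t)\|_\infty\le C\delta\,e(t)^{1/2},\label{lag}\\
(E_\delta-E_{G,\delta})(t)+\int_0^t\!\!\int S(u):\nabla u\,dx\,ds
\le(E_\delta-E_{G,\delta})(0)+C\delta\,t\,e(t),\label{regenergy}
\end{gather}
where $C$ depends only on $G$ and $M$.
\end{lemma}

\begin{proof}
Mass is conserved, so $\|m\|_1^2\le2ME_K$. By \eqref{mass},
$|\pa_t\nabla K_\delta*\rho|\le C\delta^{-3}\|m\|_1$. Integrating from $t_j$ to $t$
gives \eqref{lag}. Again by \eqref{mass}, and since $K_\delta$ is smooth and even,
\[
\frac d{dt}E_{G,\delta}=G\int m\cdot\nabla K_\delta*\rho\,dx .
\]
We integrate this, subtract it from \eqref{LFenergy}, and use \eqref{lag}.
\end{proof}

\section{Weak solutions}

By the Hardy-Littlewood-Sobolev inequality and interpolation,
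\begin{equation}\label{HLS}
\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy\le C_*\|\rho\|_1^{2/3}\int\rho^{4/3}dx
\end{equation}
for all $\rho\ge0$ on $\R^3$. Let $C_*$ be the best constant. The number
$M_c:=(6a/(GC_*))^{3/2}$ is the Chandrasekhar mass, cf.\ \cite{LY}. In this section
we assume one of the following:
\begin{equation}\label{cases}
\begin{aligned}
&\text{(i)}&&G=0\ \text{ and }\ 27/22<\gamma\le3/2,\\
&\text{(ii)}&&G>0\ \text{ and }\ 4/3<\gamma\le3/2,\\
&\text{(iii)}&&G>0,\quad\gamma=4/3,\ \text{ and }\ M<M_c .
\end{aligned}
\end{equation}
Constants may depend on the data and on the parameters of the system, but never
on $\delta$. The first lemma is the counterpart of the a-priori bound in
\cite{KRST}.

\begin{lemma}\label{bounds}
For small $\delta$ and $0\le t\le\delta^{-1/2}$ the regularized solution satisfies
\[
E_\delta(t)+\int_0^t\|\nabla u(s)\|_2^2\,ds\le C .
\]
\end{lemma}

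\begin{proof}
We have $E_{G,\delta}\le E_G\le\kappa E_I+C$ for some $\kappa<1$. In case (iii)
this is \eqref{HLS}, with $\kappa=(M/M_c)^{2/3}$. In case (ii) we use in addition
that $\rho^{4/3}\le\eps\rho^\gamma+C_\eps\rho$. The choice of the data makes
$E_\delta(0)$ bounded. So for $t\le\delta^{-1/2}$ the inequality \eqref{regenergy}
gives
\[
(1-\kappa)E_\delta(t)+\mu\int_0^t\|\nabla u\|_2^2\,ds\le C+C\delta^{1/2}e(t).
\]
We take the supremum over $t$ and absorb the last term, which is finite.
\end{proof}

The next lemma combines these bounds with Theorem~\ref{key}.

\begin{lemma}\label{density}
There is $q>3/2$ such that for every compact set
$K\subset\,]0,\infty[\times\Omega$ and all small $\delta$,
\[
\int_K\bigl(\rho^q+\rho|g|\bigr)\,dz\le C_K .
\]
Moreover $\delta\int_K\rho^6\,dz\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Fix $T>0$, on which constants may now depend. For $0<s\le1$ let
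\[
\Omega_s:=\{x\in\Omega\mid\mathrm{dist}(x,\pa\Omega)>s\},\qquad
Q_s:=\,]s,T-s[\times\Omega_s .
\]
Choose $\chi\in C_c^\infty(Q_{2s})$ with $0\le\chi\le1$, $\chi=1$ on $Q_{4s}$, and
$|\pa_t\chi|+|\nabla\chi|\le C/s$. The density $\chi\rho$, the velocity $u$, the
pressure $\chi p_\delta(\rho)$, and the stress $\chi S(u)$ satisfy \eqref{laws} with
\[
f_0=\rho\,\pa_t\chi+m\cdot\nabla\chi,\qquad
f=m\,\pa_t\chi+\bigl(m\otimes u+p_\delta(\rho)I-S(u)\bigr)\nabla\chi+\chi\rho g .
\]
By Lemma~\ref{bounds}, $\|f_0\|_1+\|f-\chi\rho g\|_1\le C/s$. For
$k=1,2,4,8,\dots$ let
\[
\Sigma_k:=\{z\in Q_{4s}\mid k\le\rho(z)<2k\}.
\]

\emph{Step 1: the force.} Let $G>0$, so that $\gamma\ge4/3$. The function
$Y(s):=1+\int_{Q_s}\rho^{14/9}dz$ is bounded in $s$ for each fixed $\delta$. We
split the convolution into the parts over $\Omega_s$ and over its complement. The
Hardy-Littlewood-Sobolev inequality and interpolation give
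\begin{equation}\label{force}
\begin{aligned}
\int_{\Omega_{2s}}\rho\;|x|^{-2}*\rho\,dx
&\le C\|\rho\|_{L^{3/2}(\Omega_s)}^2+M^2s^{-2}\\
&\le C\|\rho\|_{4/3}^{4/9}\int_{\Omega_s}\rho^{14/9}dx+M^2s^{-2}.
\end{aligned}
\end{equation}
Together with \eqref{lag} this shows that
\[
\|\chi\rho g\|_1+\|f\|_1\le F:=C\bigl(s^{-2}+Y(s)\bigr).
\]
Theorem~\ref{key} with $q=1$ and $N=C/s$, and the energy bound, now yield
\[
k^{4/3}|\Sigma_k|\le Cp_\delta(k)|\Sigma_k|
\le Cs^{-5/4}k^{-1/4}+C\min\{1,F^{4/3}k^{-1/3}\}.
\]
We multiply by $k^{2/9}$ and sum over $k$, splitting the last sum at $k=F^4$. Since
$2/9<1/4$,
\[
Y(4s)\le C\bigl(s^{-5/4}+F^{8/9}\bigr)\le Cs^{-2}\,Y(s)^{8/9}.
\]
We iterate this inequality. As $Y$ is bounded for fixed $\delta$, the remainder
$(8/9)^j\log Y(4^{-j}s)$ tends to zero, and
\[
\log Y(s)\le\sum_{j\ge1}(8/9)^{j-1}\log\bigl(C\,16^js^{-2}\bigr).
\]
The right hand side is finite and independent of $\delta$. So $\rho^{14/9}$ and
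$\rho g$ are locally bounded in $L^1$, uniformly in $\delta$. If $G=0$, then $g=0$
and this step is not needed.

\emph{Step 2: the density.} Suppose that $\rho$ is bounded in
$L^q_{\mathrm{loc}}(]0,\infty[\times\Omega)$, uniformly in $\delta$, for some
$q\in[1,3/2]$. This is true for $q=1$. By Step~1 and Theorem~\ref{key}, and since
$\theta(q)<1/3$,
\begin{equation}\label{levels}
p_\delta(k)|\Sigma_k|\le C_s\,k^{-\theta(q)} .
\end{equation}
Hence $\rho$ is bounded in $L^{\tilde q}_{\mathrm{loc}}$ for every
$\tilde q<\gamma+\theta(q)$. The function $q-\theta(q)$ is increasing, so that
\[
\gamma+\theta(q)-q\ge\gamma+\frac3{11}-\frac32=\gamma-\frac{27}{22}>0 .
\]
After finitely many repetitions the exponent exceeds $3/2$.

Finally, $\delta\rho^6\le2^6p_\delta(k)$ on $\Sigma_k$. So for every power $l$ of
$2$, \eqref{levels} implies that
$\delta\int_{Q_{4s}}\rho^6dz\le C\delta l^6+C_sl^{-1/4}$. We let $\delta\to0$ and
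then $l\to\infty$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $0\le\rho_0\in L^\gamma(\Omega)$ and $\int|m_0|^2/\rho_0\,dx<\infty$, and assume
one of the conditions \eqref{cases}, where $M=\int\rho_0\,dx$. Then there exist
\[
0\le\rho\in L^\infty(0,\infty;L^\gamma(\Omega)),\qquad
u\in L^2(0,\infty;H_0^1(\Omega))
\]
with $\rho|u|^2\in L^\infty(0,\infty;L^1(\Omega))$ which have the following
properties.
\begin{itemize}
\item[(a)] The function $\rho$ is a renormalized solution of \eqref{mass} in
$\mathcal D'(]0,\infty[\times\R^3)$. On $]0,\infty[\times\Omega$ we have
$\rho\in L^q_{\mathrm{loc}}$ for some $q>3/2$ and
$G\rho\nabla U\in L^1_{\mathrm{loc}}$, and \eqref{mom}, \eqref{pot} hold in the
sense of distributions.
\item[(b)] The map $t\mapsto(\rho,\rho u)(t)\in L^\gamma\times L^{2\gamma/(\gamma+1)}$
is weakly continuous on $[0,\infty[$ and equals $(\rho_0,m_0)$ at $t=0$.
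\item[(c)] For all $t\ge0$ we have $\int\rho(t)\,dx=M$ and
\[
E(t)+\int_0^t\!\!\int S(u):\nabla u\,dx\,ds\le E(0).
\]
\end{itemize}
\end{theorem}

\noindent{\bf Remark.} In cases (i) and (ii) the data are arbitrarily large. In
case (iii) only the mass is restricted, and the restriction enters only through
Lemma~\ref{bounds}. We do not claim that the exponent $27/22$ is optimal.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(\rho_n,u_n)$ be regularized solutions with $\delta_n\to0$, momenta $m_n$, and
forces $g_n$. We pass to subsequences without relabeling, and a bar denotes a weak
limit. By a diagonal argument it suffices to work on $Q:=\,]0,T[\times\Omega$. The
bounds of Lemma~\ref{bounds} do not depend on $T$.

We shall use the following observation.
\begin{itemize}
\item[($*$)] Let $J$ be a bounded interval, $\Omega'$ a bounded open set, and
$r>6/5$. Let $(w_n)$ be bounded in $L^2(J;L^r(\Omega'))$ and in
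$L^\infty(J;L^1(\Omega'))$, and let $w_n(t)\to w(t)$ in $\mathcal D'(\Omega')$ for
every $t$. Then $w_n\to w$ in $L^2(J;H^{-1}(\Omega'))$.
\end{itemize}
Indeed, $L^1$ embeds compactly into $H^{-3}$, so $w_n\to w$ in $L^2(J;H^{-3})$ by
dominated convergence. Since $L^r$ embeds compactly into $H^{-1}$, we have
$\|w\|_{H^{-1}}\le\eps\|w\|_r+C_\eps\|w\|_{H^{-3}}$, and ($*$) follows.

\emph{Step 1: weak limits.} If $G>0$ and $\zeta\in C_c^\infty(\Omega;\R^3)$, then
\[
\int\rho_n\,\zeta\cdot\nabla K_{\delta_n}*\rho_n\,dx
=\frac12\iint(\zeta(x)-\zeta(y))\cdot\nabla K_{\delta_n}(x-y)\,
\rho_n(x)\rho_n(y)\,dx\,dy .
\]
The kernel is bounded by $C/|x-y|$, so this expression is bounded uniformly in $n$
and $t$. Lemma~\ref{bounds}, \eqref{lag}, and the equations thus show that $\rho_n$
and $m_n$ are equicontinuous in $t$ as distributions. Hence
\[
\rho_n\to\rho\ \text{ in }C_w([0,T];L^\gamma),\qquad
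m_n\to m\ \text{ in }C_w([0,T];L^{2\gamma/(\gamma+1)}),
\]
and $u_n\rightharpoonup u$ in $L^2(0,T;H_0^1)$. As $\gamma>6/5$, ($*$) applies to
$\rho_n$, and $m=\rho u$. This proves \eqref{mass}, conservation of mass, and (b).

In the double integral above, and likewise in $E_{G,\delta_n}$, the region
$|x-y|<\eps$ contributes at most
\[
C\eps^{1/2}\iint\frac{\rho_n(x)\rho_n(y)}{|x-y|^{3/2}}\,dx\,dy
\le C\eps^{1/2}\|\rho_n\|_{4/3}^2 .
\]
Away from the diagonal the kernels converge uniformly. So both integrals converge,
for every $t$, to the corresponding integrals for $\rho$. Now (c) follows from
\eqref{regenergy} by lower semicontinuity. The limit $\rho$ inherits the local
$L^{14/9}$ bound when $G>0$. By \eqref{force} we then have
$\rho\;|x|^{-2}*\rho\in L^1_{\mathrm{loc}}(Q)$, so the symmetrization can be undone
in the limit, and $\rho_ng_n\to G\rho\nabla U$ in $\mathcal D'(Q)$.

Let $J\times\Omega'$ be relatively compact in $Q$, and let $q>3/2$ be as in
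Lemma~\ref{density}. Then $m_n=\sqrt{\rho_n}\,\sqrt{\rho_n}u_n$ is bounded in
\begin{equation}\label{mbound}
L^{2q}(J;L^r(\Omega')),\qquad r:=\frac{2q}{q+1}>\frac65 .
\end{equation}
By ($*$), $m_n\to m$ in $L^2(J;H^{-1}(\Omega'))$. Since $u_n$ is bounded in
$L^2(0,T;L^6)$, the product $m_n\otimes u_n$ is bounded in
$L^{r_1}(J\times\Omega')$ for some $r_1>1$, and it converges weakly there to
$\rho u\otimes u$. Also $\rho_n^\gamma$ is bounded in
$L^{q/\gamma}_{\mathrm{loc}}$ with $q/\gamma>1$, and $\delta_n\rho_n^6\to0$ in
$L^1_{\mathrm{loc}}$. Thus \eqref{mom} holds with $\ov{\rho^\gamma}$ in place of
$\rho^\gamma$. It remains to show that $\rho$ is renormalized and that
$\rho_n\to\rho$ in $L^1(Q)$.

\emph{Step 2: the effective viscous flux.} Let $b\in\mathcal B$ and
$\nu:=2\mu+\lambda>0$. We claim that
\begin{equation}\label{flux}
a\bigl(\ov{\rho^\gamma b(\rho)}-\ov{\rho^\gamma}\;\ov{b(\rho)}\bigr)
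=\nu\bigl(\ov{b(\rho)\div u}-\ov{b(\rho)}\div u\bigr)\quad\text{a.e.\ in }Q .
\end{equation}
Put $b_n:=b(\rho_n)$ and $h_n:=(b(\rho_n)-b'(\rho_n)\rho_n)\div u_n$, so that
$\pa_tb_n+\div(b_nu_n)=h_n$. Then $h_n\rightharpoonup\bar h$ in $L^2$ and
$b_n\to\bar b$ in $C_w([0,T];L^l)$ for every $l<\infty$. Using ($*$) we get
\begin{equation}\label{barb}
\pa_t\bar b+\div(\bar bu)=\bar h\quad\text{in }\mathcal D'(]0,T[\times\R^3).
\end{equation}
Let $\Delta^{-1}$ be the inverse Laplacian on $\R^3$ and
$\cR:=(\pa_i\pa_j\Delta^{-1})_{i,j}$. The fields
$\xi_n:=\nabla\Delta^{-1}(b_n-\bar b)$ tend to zero uniformly on $Q$, and
\[
\nabla\xi_n=\cR(b_n-\bar b),\qquad
\pa_t\xi_n=-\cR(b_nu_n-\bar bu)+\nabla\Delta^{-1}(h_n-\bar h).
\]
In particular $\div\xi_n\in L^\infty$, $\nabla\xi_n\in L^l$ for $1<l<\infty$, and
$\pa_t\xi_n\in L^2(0,T;L^6)$. So for $\eta\in C_c^\infty(Q)$ we may test
\eqref{regmom} with $\eta\xi_n$.

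All terms in which $\xi_n$ is not differentiated tend to zero; for the force term
this uses Lemma~\ref{density}. Since $\nabla\xi_n$ is symmetric, integration by
parts gives
\[
\int\eta\,S(u_n):\nabla\xi_n\,dz=\nu\int\eta\,(b_n-\bar b)\div u_n\,dz+o(1).
\]
Therefore
\[
\int\eta\,(a\rho_n^\gamma-\nu\div u_n)(b_n-\bar b)\,dz=-I_n+o(1),\qquad
I_n:=\int\eta\,m_n\cdot(\pa_t\xi_n+u_n\cdot\nabla\xi_n)\,dz,
\]
and \eqref{flux} follows if $I_n\to0$. With $\Gamma(w,b):=(\cR b)w-b\,\cR w$ we have
\[
\begin{aligned}
I_n={}&\int u_n\cdot\Gamma(\eta m_n,b_n)\,dz
-\int\eta\,(m_n\otimes u_n):\cR\bar b\,dz\\
&+\int\eta\,m_n\cdot\cR(\bar bu)\,dz
+\int\eta\,m_n\cdot\nabla\Delta^{-1}(h_n-\bar h)\,dz .
\end{aligned}
\]
We use the following form of the div-curl lemma \cite{FNP}: if
$w_n\rightharpoonup w$ in $L^{l_1}(\R^3)$ and $b_n\rightharpoonup b$ in
$L^{l_2}(\R^3)$, with finite exponents satisfying $1/l_1+1/l_2<1$, then
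$\Gamma(w_n,b_n)\to\Gamma(w,b)$ as distributions. It shows that
$\Gamma(\eta m_n,b_n)(t)\to\Gamma(\eta m,\bar b)(t)$ for every $t$. This sequence is
bounded in $L^\infty(0,T;L^1(\Omega))$ and, by \eqref{mbound}, in
$L^2(0,T;L^{r_2}(\Omega))$ for $6/5<r_2<r$. By ($*$) it converges in
$L^2(0,T;H^{-1}(\Omega))$.

By this and Step~1, the first three integrals in $I_n$ converge to the same
expressions in $u$, $m$, $\bar b$, and these add up to zero. The last integral
tends to zero, because $m_n$ converges strongly in $L^2(J;H^{-1}(\Omega'))$ while
$\eta\nabla\Delta^{-1}(h_n-\bar h)\rightharpoonup0$ in $L^2(J;H_0^1(\Omega'))$, where
$J\times\Omega'$ contains the support of $\eta$. This proves \eqref{flux}.

\emph{Step 3: renormalization.} Fix a smooth concave function $T_1$ on $[0,\infty[$
with $T_1(y)=y$ for $y\le1$ and $T_1(y)=2$ for $y\ge3$. For $k\in\mathbb N$ let
$T_k(y):=kT_1(y/k)$, and write $\ov{T_k}$ for the weak limit of $T_k(\rho_n)$. By
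the bound in $L^\gamma$,
\begin{equation}\label{tail}
\|T_k(\rho)-\rho\|_{L^1(Q)}+\|\ov{T_k}-\rho\|_{L^1(Q)}\le Ck^{1-\gamma}.
\end{equation}
For $y,w\ge0$ we have
$|T_k(y)-T_k(w)|^{\gamma+1}\le(y^\gamma-w^\gamma)(T_k(y)-T_k(w))$. By convexity
$\ov{\rho^\gamma}\ge\rho^\gamma$, and by concavity $\ov{T_k}\le T_k(\rho)$. Hence,
for $\eta\in C_c^\infty(Q)$ with $0\le\eta\le1$,
\begin{equation}\label{mono}
\limsup_{n\to\infty}\int\eta\,|T_k(\rho_n)-T_k(\rho)|^{\gamma+1}dz
\le\int\eta\,\bigl(\ov{\rho^\gamma T_k(\rho)}-\ov{\rho^\gamma}\;\ov{T_k}\bigr)\,dz .
\end{equation}
By \eqref{flux} the right hand side equals
\[
\frac\nu a\lim_{n\to\infty}\int\eta\,(T_k(\rho_n)-\ov{T_k})\div u_n\,dz
\le C\limsup_{n\to\infty}\|T_k(\rho_n)-T_k(\rho)\|_{L^2(Q)},
\]
with $C$ independent of $\eta$ and $k$. Since $T_k$ is bounded we can let
$\eta\to1$. As $\gamma+1>2$, we conclude that
\begin{equation}\label{osc}
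\limsup_{n\to\infty}\|T_k(\rho_n)-T_k(\rho)\|_{L^{\gamma+1}(Q)}
+\|\ov{T_k}-T_k(\rho)\|_{L^{\gamma+1}(Q)}\le C
\end{equation}
uniformly in $k$.

The bounded function $\ov{T_k}$ solves \eqref{barb}, with right hand side $\bar h_k$
the weak limit of $\tau_{k,n}\div u_n$, where
$\tau_{k,n}:=T_k(\rho_n)-T_k'(\rho_n)\rho_n$. So \eqref{renorm} holds for
$w=\ov{T_k}$ and $h=\bar h_k$. Let $b\in\mathcal B$ with $b'=0$ on $[R,\infty[$, and
let $Z_k:=\{z\in Q\mid\ov{T_k}\le R\}$. Then
\[
\|b'(\ov{T_k})\bar h_k\|_1\le C\limsup_{n\to\infty}\|\tau_{k,n}\|_{L^2(Z_k)} .
\]
Now $0\le\tau_{k,n}\le T_k(\rho_n)$, and $\tau_{k,n}=0$ where $\rho_n\le k$. Thus
$\|\tau_{k,n}\|_1\le Ck^{1-\gamma}$, while by \eqref{osc} the quantity
$\limsup_n\|\tau_{k,n}\|_{L^{\gamma+1}(Z_k)}$ is bounded in $k$. By interpolation
$b'(\ov{T_k})\bar h_k\to0$ in $L^1$. We let $k\to\infty$ in \eqref{renorm}, using
\eqref{tail}, and find that $\rho$ is renormalized. In particular
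$\rho\in C([0,T];L^1)$.

\emph{Step 4: strong convergence.} Let $L_k(y):=y\int_1^yT_k(s)s^{-2}ds$, so that
$yL_k'-L_k=T_k$. This function equals $y\log y$ on $[0,k]$ and is affine for large
$y$. Write it as a linear function plus a function $b$ which is constant for large
$y$, and approximate $b$ by $b(\cdot+\eps)-b(\eps)\in\mathcal B$. In this way
\eqref{mass} and \eqref{renorm} give
\[
\int L_k(\rho(t))\,dx=\int L_k(\rho_0)\,dx-\int_0^t\!\!\int T_k(\rho)\div u\,dx\,ds ,
\]
and the same identity holds for $(\rho_n,u_n)$. By \eqref{flux} and \eqref{mono} we
have $\ov{T_k(\rho)\div u}\ge\ov{T_k}\div u$. Hence for every $t\in[0,T]$,
\[
\begin{aligned}
\limsup_{n\to\infty}\int\bigl(L_k(\rho_n(t))-L_k(\rho(t))\bigr)\,dx
&\le\int_0^t\!\!\int\bigl(T_k(\rho)-\ov{T_k}\bigr)\div u\,dx\,ds\\
&\le C\|T_k(\rho)-\ov{T_k}\|_{L^2(Q)} .
\end{aligned}
\]
By \eqref{tail}, \eqref{osc}, and interpolation, this tends to zero as
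$k\to\infty$. For $y\ge k$ we have $|L_k(y)-y\log y|\le y\log y$. In view of the
bound in $L^\gamma$ we conclude that
\[
\limsup_{n\to\infty}\int\rho_n(t)\log\rho_n(t)\,dx\le\int\rho(t)\log\rho(t)\,dx .
\]
Since $\rho_n(t)\rightharpoonup\rho(t)$ in $L^\gamma$ and $y\log y$ is strictly
convex, $\rho_n(t)\to\rho(t)$ in $L^1(\Omega)$. So $\rho_n\to\rho$ in $L^1(Q)$ and
$\ov{\rho^\gamma}=\rho^\gamma$, which completes the proof of (a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Br} Y.~Brenier, Polar factorization and monotone rearrangement of
vector-valued functions, \emph{Comm. Pure Appl. Math.} \textbf{44} (1991), 375--417.

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, Ordinary differential equations,
transport theory and Sobolev spaces, \emph{Invent. Math.} \textbf{98} (1989),
511--547.

\bibitem{DFPS} B.~Ducomet, E.~Feireisl, H.~Petzeltov\'a, and I.~Stra\v{s}kraba,
Global in time weak solutions for compressible barotropic self-gravitating fluids,
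\emph{Discrete Contin. Dyn. Syst.} \textbf{11} (2004), 113--130.

\bibitem{F1} E.~Feireisl, On compactness of solutions to the compressible isentropic
Navier-Stokes equations when the density is not square integrable,
\emph{Comment. Math. Univ. Carolin.} \textbf{42} (2001), 83--98.

\bibitem{F2} E.~Feireisl, \emph{Dynamics of Viscous Compressible Fluids}, Oxford
University Press, 2004.

\bibitem{FNP} E.~Feireisl, A.~Novotn\'y, and H.~Petzeltov\'a, On the existence of
globally defined weak solutions to the Navier-Stokes equations,
\emph{J. Math. Fluid Mech.} \textbf{3} (2001), 358--392.

\bibitem{Hu1} X.~Hu, Hausdorff dimension of concentration for isentropic compressible
Navier-Stokes equations, \emph{Arch. Ration. Mech. Anal.} \textbf{234} (2019).

\bibitem{Hu2} X.~Hu, Weak solutions for compressible isentropic Navier-Stokes
equations in three dimensions, \emph{Arch. Ration. Mech. Anal.} \textbf{242} (2021).

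\bibitem{JZ} S.~Jiang and P.~Zhang, On spherically symmetric solutions of the
compressible isentropic Navier-Stokes equations, \emph{Comm. Math. Phys.}
\textbf{215} (2001), 559--581.

\bibitem{KRST} M.~Kunzinger, G.~Rein, R.~Steinbauer, and G.~Teschl, Global weak
solutions of the relativistic Vlasov-Klein-Gordon system, \emph{Comm. Math. Phys.}
\textbf{238} (2003), 367--378; arXiv:math/0209303.

\bibitem{LL} J.-M.~Lasry and P.-L.~Lions, A remark on regularization in Hilbert
spaces, \emph{Israel J. Math.} \textbf{55} (1986), 257--266.

\bibitem{LY} E.~H.~Lieb and H.-T.~Yau, The Chandrasekhar theory of stellar collapse
as the limit of quantum mechanics, \emph{Comm. Math. Phys.} \textbf{112} (1987),
147--174.

\bibitem{Li} P.-L.~Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol.~2:
Compressible Models}, Oxford University Press, 1998.

\bibitem{Mc} R.~J.~McCann, A convexity principle for interacting gases,
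\emph{Adv. Math.} \textbf{128} (1997), 153--179.

\bibitem{NS} A.~Novotn\'y and I.~Stra\v{s}kraba, \emph{Introduction to the
Mathematical Theory of Compressible Flow}, Oxford University Press, 2004.

\bibitem{PW1} P.~I.~Plotnikov and W.~Weigant, Isothermal Navier-Stokes equations and
Radon transform, \emph{SIAM J. Math. Anal.} \textbf{47} (2015), 626--653.

\bibitem{PW2} P.~I.~Plotnikov and W.~Weigant, Steady 3D viscous compressible flows
with adiabatic exponent $\gamma\in(1,\infty)$, \emph{J. Math. Pures Appl.}
\textbf{104} (2015), 58--82.

\bibitem{Se} D.~Serre, Divergence-free positive symmetric tensors and fluid dynamics,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{35} (2018), 1209--1234.

\end{thebibliography}

\end{document}
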